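\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rems}[thm]{Remarks}

\DeclareMathOperator{\GG}{GG}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\im}{im}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\V}{\mathbb V}
\newcommand{\Bp}{\mathbb B_+}
\newcommand{\Dom}{\mathcal D}
\newcommand{\h}{\mathfrak h}
\newcommand{\eps}{\varepsilon}

\title{The Green--Griffiths locus of varieties supporting a variation of Hodge structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
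\maketitle

\begin{abstract}
Let $V$ be a smooth complex quasiprojective variety carrying an integral polarized variation of Hodge structure whose period map is proper and immersive.

We determine the Green--Griffiths locus of $V$, which is defined by the logarithmic jet differentials of all orders vanishing on an ample divisor. It is the union of the finite images in $V$ of products of two curves and of locally symmetric varieties of rank at least two. We prove the corresponding statement for jets of maps from $\C^p$, for every $p$. If the period map is only generically immersive and the monodromy is simple, the locus is a proper subset unless the period map dominates a locally symmetric variety of rank at least two. Jets of arbitrarily high order are needed for this.

The proof rests on a plurisubharmonic function on jet spaces, which produces local products, and on the Ax--Schanuel theorem.
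\end{abstract}

\section{Introduction}

A variation of Hodge structure forces its base to carry many logarithmic symmetric differentials \cite{Zuo,BKT,BC}. Rapion \cite{Rap} studied where these tensors, and their analogues built from $p$-forms, have to vanish. He bounded their base loci by a pointwise condition on the Higgs field, and computed them for locally symmetric varieties. In this article we allow differential operators of every order. We show that the resulting locus has an exact geometric description on every variety with a proper immersive period map.

Throughout, $\bar V$ is a connected smooth complex projective variety of positive dimension, $D\subset \bar V$ is a simple normal crossing divisor, and $V:=\bar V\setminus D$. We write $\Z$-PVHS and $\C$-PVHS for integral and complex polarized variations of Hodge structure.

\subsection{The Green--Griffiths locus}

Fix $1\le p\le\dim V$, and let $J_k$ be the space of $k$-jets of maps $(\C^p,0)\to V$. Let $B_k\subset J_k$ be the common zero set of the logarithmic jet differentials of order $k$ with values in the dual of an ample line bundle (see Section~\ref{sec:jets}). Let $\GG^p_k(V)\subset V$ be the Zariski closure of the set of origins of the \emph{immersive} jets in $B_k$. These sets decrease with $k$, and we put
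\[
\GG^p(V):=\bigcap_{k\ge1}\GG^p_k(V),\qquad \GG(V):=\GG^1(V).
\]
The restriction to immersive jets matters, since on the jets $t\mapsto x+t^kv$ a jet differential reduces to a symmetric differential.

The \emph{Green--Griffiths locus} $\GG(V)$ contains all entire curves \cite{GG,Dem97,DL}, and it marks the limit of what jet differentials alone can prove about hyperbolicity. It can be large on a hyperbolic variety. Green pointed this out for compact Hilbert modular surfaces \cite[p.~200]{Lang}. Diverio and Rousseau \cite{DR} proved that $\GG(X)=X$ when the projective manifold $X$ is a product, or a quotient of a bounded symmetric domain of rank at least two. We prove that, in the presence of a period map, these are the only obstructions.

\begin{thm}\label{thm:one}
Suppose $V$ carries a $\Z$-PVHS whose period map is proper and immersive. Then $\GG(V)$ is the union of the images of the finite morphisms $W\to V$, where $W$ is a product of two curves or a locally symmetric variety of rank at least two.
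\end{thm}

The hypothesis holds for every smooth closed subvariety of a Shimura variety of neat level, and for every projective base of a smooth projective family with immersive period map. The theorem includes the assertion that the union is Zariski closed. Chen, Hu, Sun and Zuo \cite{CHSZ} studied the locus swept out by products. They proved that it is not Zariski dense when the derived Mumford--Tate group is simple and the Mumford--Tate domain is not Hermitian of rank at least two.

Properness is not needed for the following consequence of our method.

\begin{thm}\label{thm:simple}
Suppose $V$ carries a $\Z$-PVHS whose period map is immersive at some point and whose algebraic monodromy group is almost $\Q$-simple. If $\GG(V)=V$, then the monodromy domain is a bounded symmetric domain of rank at least two, of the same dimension as $V$.
\end{thm}

For example, let $V$ be a smooth subvariety of a Siegel modular variety, with monodromy Zariski dense in $\mathrm{Sp}_{2g}$. If $V$ has positive codimension, then $\GG(V)\ne V$.

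Symmetric differentials cannot prove Theorem~\ref{thm:simple}, and neither can jet differentials of any fixed order.

\begin{prop}\label{prop:order}
For every $k\ge1$, there is a smooth projective variety $V$ carrying a $\Z$-PVHS with immersive period map and almost $\Q$-simple monodromy, such that $\GG^1_k(V)=V$ and $\GG(V)\neq V$. In particular, $\Omega^1_V$ is not Viehweg-big.
\end{prop}

Unlike curvature estimates, jet differentials can be reduced modulo primes. This gives an Arakelov inequality which is uniform in the characteristic.

\begin{cor}\label{cor:charp}
Under the hypotheses of Theorem~\ref{thm:simple}, suppose that the monodromy domain is not a bounded symmetric domain of rank at least two and of dimension $\dim V$. Let $A$ be ample on $\bar V$. There are a dense open subset $U\subset V$, a model of $(\bar V,D,A,U)$ over a finitely generated ring $R\subset\C$, and $c>0$, such that
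\[
\deg f^*A\le c\,\bigl(2g(C)-2+\# f^{-1}(D)\bigr)
\]
for every algebraically closed field $K$ over $R$, every smooth projective curve $C$ over $K$, and every $f:C\to\bar V_K$ which is birational onto its image and meets $U_K$.
\end{cor}

\subsection{Intermediate loci and split germs}

A symmetric power of $\Omega^p_{\bar V}(\log D)$ gives jet differentials of order one in $p$ variables. Hence $\GG^p(V)$ lies in the projection of the augmented base locus studied in \cite{Rap}. We describe $\GG^p(V)$ both locally and globally. The local description uses the Hodge metric $\tr(\theta(v)\theta(w)^*)$ on $V$, where $\theta$ is the Higgs field.

\begin{defi}
A \emph{split $p$-germ} at $x\in V$ is a holomorphic germ $\psi:(\C\times\C^p,0)\to(V,x)$ of generic rank $p+1$ such that the two factors are everywhere orthogonal for the pull-back of the Hodge metric.
\end{defi}

For a locally symmetric variety $X$ with curvature tensor $R$, let $l(X)$ be the largest dimension of $\ker R(v,\bar v)$ for $v\ne0$. It is positive exactly when $X$ has rank at least two. We call $X$ \emph{irreducible} if its lattice is irreducible. For a curve $X$ we put $l(X):=0$.

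\begin{thm}\label{thm:main}
Suppose $V$ carries a $\Z$-PVHS whose period map is proper and immersive. For $x\in V$ and $1\le p\le \dim V$, the following are equivalent.
\begin{itemize}
\item[(a)] $x\in\GG^p(V)$.
\item[(b)] There is a split $p$-germ at $x$.
\item[(c)] The point $x$ lies in the image of a finite morphism $X\times B\to V$, where $X$ is a smooth curve or an irreducible locally symmetric variety of rank at least two, $B$ is an irreducible variety (possibly a point), and $l(X)+\dim B\ge p$.
\end{itemize}
\end{thm}

Theorem~\ref{thm:one} is the case $p=1$, since a reducible locally symmetric variety is finitely covered by a product. The integer $l$ is the threshold found for locally symmetric varieties in \cite[Theorem 1.5]{Rap}. One implication holds without integrality, properness, or any condition on the local monodromy.

\begin{thm}\label{thm:local}
Suppose $V$ carries a $\C$-PVHS whose period map is immersive at a point $x\in\GG^p(V)$. Then there is a split $p$-germ at $x$.
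\end{thm}

\begin{rems}
\begin{itemize}
\item Along a split germ with coordinates $(s,t)$, the relation $[\theta(\partial_s)^*,\theta(\partial_t)]=0$ holds identically (Lemma~\ref{lem:orth}). So Theorem~\ref{thm:local} gives an integrated form of the pointwise condition of \cite[Theorem 1.8]{Rap}.
\item When the period map is ramified or not proper, we obtain upper bounds for $\GG^p(V)$, but we do not determine it.
\end{itemize}
\end{rems}

\subsection{Outline of the proofs}

In Section~\ref{sec:complex}, we attach to a jet the holomorphic Taylor coefficients of the Hodge metric along it. The sum of their squared norms is plurisubharmonic where it is small. This is a formal version of the usual comparison of two harmonic metrics (see \cite[Lemma 3.1]{Sim}). As in \cite{Rap}, we pass from a metric to a base locus by a theorem of Nakamaye type. We use the one of \cite{ELMNP}, which needs no nefness. It shows that a jet in $B_k$ can be translated inside $V$, much as in the proof of Bloch's theorem by jets \cite{GG}. Letting $k$ tend to infinity gives a split germ.

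In Section~\ref{sec:integral}, we evaluate a split germ $\psi$ on a grid, obtaining $a^2$ points $\psi(s_i,t_j)$. Their periods depend algebraically on only $O(a)$ parameters. The Ax--Schanuel theorem \cite{BT} then determines the Zariski closure of $\psi$. The use of Ax--Schanuel on high powers of a variety is inspired by Gao's work on the Betti map \cite{Gao}.

In Section~\ref{sec:ls}, we prove that (c) implies (a), and Proposition~\ref{prop:order}. We use a maximum principle along directions of zero bisectional curvature, in the spirit of Mok \cite{Mok}. For compact varieties and $p=1$, this implication is essentially in \cite{DR}.

\section{Jet differentials and augmented base locus}

\subsection{Jet differentials}\label{sec:jets}

See \cite{DL} for logarithmic jets and \cite{PR} for jets in several variables. The bundle $J_k\to V$ extends to a bundle of affine spaces $\bar J_k\to\bar V$. In coordinates in which $D=\{z_1\cdots z_r=0\}$, its fibre coordinates are the Taylor coefficients of degrees $1,\dots,k$ of $z_i(t)/z_i(0)$ for $i\le r$, and of $z_i(t)$ for $i>r$. The group $\C^*$ acts by $(\lambda j)(t)=j(\lambda t)$. Let $E_{k,m}$ be the vector bundle of fibrewise polynomials of weight $m$. These bundles are functorial for morphisms of logarithmic pairs.

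By definition, $B_k\subset J_k$ is the common zero set of the spaces $H^0(\bar V,E_{k,m}\otimes A^{-1})$, for all $m$ and all ample $A$. It is stable under $\C^*$, and truncation maps $B_{k+1}$ to $B_k$. By noetherianity, $\GG^p_k(V)=\GG^p(V)$ for large $k$.

\begin{lem}\label{lem:formal}
The origins of the immersive formal germs $\gamma$ in $p$ variables with $j_k\gamma\in B_k$ for all $k$ are dense in $\GG^p(V)$ for the Euclidean topology.
\end{lem}

\begin{proof}
For large $k$, the origins of the immersive jets in $B_k$ form a dense constructible subset of $\GG^p(V)$. A very general point $x$ of any component lies in all these subsets. The immersive jets of $B_k$ at $x$ then form an inverse sequence of non-empty complex varieties. Its limit is non-empty because $\C$ is uncountable.
\end{proof}

\subsection{Metric tools}

We write $\Bp$ for the augmented base locus and $\vol_{W|Z}$ for the restricted volume. We use the following results of Ein, Lazarsfeld, Musta\c t\u a, Nakamaye and Popa.

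\begin{thm}[{\cite[Proposition 1.1, Theorem B, Theorem 5.7]{ELMNP}}]\label{thm:elmnp}
Let $W$ be a smooth projective variety and $Z\subset W$ an irreducible subvariety of dimension $d$.
\begin{itemize}
\item If $Z$ is a component of $\Bp(L)$, then $d\ge1$, and $\vol_{W|Z}(L')\to0$ when $L'\to L$ through $\Q$-divisors with $Z\not\subset\Bp(L')$.
\item If $d\ge 1$ and $Z\not\subset\Bp(N)$, then $\vol_{W|Z}(N)$ is the asymptotic moving intersection number of $N$ with $Z$. In particular, it bounds the integral over $Z$ of the $d$-th power of the Fubini--Study form of any linear subsystem of $|N|$, taken outside the base locus.
\end{itemize}
\end{thm}

\begin{lem}\label{lem:discs}
Let $L$ be a line bundle on a smooth projective variety $W$, with a singular metric of semipositive curvature $T$ which is smooth on a Euclidean open set $O$. Then every point of $\Bp(L)\cap O$ is a limit of centres of non-constant holomorphic discs in $O$ on which $T$ vanishes.
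\end{lem}

\begin{proof}
Let $Z$ be a component of $\Bp(L)$ meeting $O$, and let $d\geq1$ be its dimension. Demailly's approximation theorem \cite[Chapter 13]{Dem12} gives an ample $G$ and sections $\sigma_{m,i}$ of $L^m\otimes G$ such that $\varphi_m:=\frac1m\log\sum_i|\sigma_{m,i}|^2$ converges locally uniformly on $O$ to the weight of the metric. After multiplying by the sections of a fixed very ample bundle, we can suppose that $\Bp(L^m\otimes G)$ does not meet $O$. Monge--Amp\`ere measures converge weakly under locally uniform limits. So Theorem~\ref{thm:elmnp} gives
\[
\int_{Z_{\rm reg}\cap O}T^d\le\liminf_m\int_{Z_{\rm reg}\cap O}(dd^c\varphi_m)^d\le\lim_m\vol_{W|Z}\bigl(L+\tfrac1mG\bigr)=0 .
\]
Thus $T|_Z$ is degenerate on $Z_{\rm reg}\cap O$. On the dense open subset where its rank is locally constant, its kernel is a non-zero complex distribution. This distribution is integrable since $T$ is closed, and its leaves contain the required discs.
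\end{proof}

We also need a form of the semicontinuity of dimension.

\begin{lem}\label{lem:semicont}
Let $X$ and $X_\nu$ be closed analytic subsets of a ball $U\subset\C^n$. Suppose that $X_\nu$ has dimension at least $q\ge1$ at a point $x_\nu$, that $x_\nu\to x\in U$, and that $X$ contains every cluster point in $U$ of every sequence $y_\nu\in X_\nu$. Then $\dim_xX\ge q$.
\end{lem}

\begin{proof}
Otherwise, there are an affine subspace $\Pi\ni x$ of codimension $q-1$ and a small sphere centred at $x$ which does not meet $X\cap\Pi$. Let $\Pi_\nu$ be the parallel subspace through $x_\nu$. For large $\nu$, the set $X_\nu\cap\Pi_\nu$ misses the sphere and has positive dimension at $x_\nu$. This gives a compact analytic subset of positive dimension in a ball, which is impossible.
\end{proof}

\section{Varieties supporting a complex PVHS}\label{sec:complex}

This section is devoted to Theorem~\ref{thm:local}. Let $\V=\bigoplus_i\V^i$ be a $\C$-PVHS on $V$, polarized by a flat Hermitian form $Q$.

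\subsection{The Weil operator}

Let $C$ be the endomorphism equal to $(-1)^i$ on $\V^i$. The Hodge metric of $\V$ is $Q(C\cdot,\cdot)$. For an endomorphism $f$, we write $f^*$ for its adjoint for the Hodge metric, $f^\dagger$ for its adjoint for $Q$, and $|f|^2=\tr(ff^*)$.

The flat connection is $d=\nabla+\theta+\theta^*$, where $\nabla$ preserves the grading and the Hodge metric. We work in local flat trivializations with fibre $H$, possibly after a holomorphic pull-back. For a holomorphic coordinate $u$, put $\theta_u:=\theta(\partial_u)$. Then $\theta^*(\partial_{\bar u})=\theta_u^*=-\theta_u^\dagger$. Flatness gives
\begin{equation}\label{eq:flat}
[\theta_u,\theta_v]=0,\quad \nabla_u\theta_v=\nabla_v\theta_u,\quad \nabla_{\bar u}\theta_v=0,\quad [\nabla_u,\nabla_{\bar u}]=-[\theta_u,\theta_u^*],
\end{equation}
and therefore
\begin{equation}\label{eq:deriv}
\partial_u\theta_v=\nabla_u\theta_v,\qquad \partial_{\bar u}\theta_v=[\theta_u^*,\theta_v],\qquad \partial_u\theta_v^*=[\theta_u,\theta_v^*].
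\end{equation}
As $\nabla C=0$ and $C$ anticommutes with $\theta$ and $\theta^*$, we have $C^{-1}dC=-2(\theta+\theta^*)$. With \eqref{eq:deriv}, this gives the harmonic map equation
\begin{equation}\label{eq:harm}
\partial_{\bar u}(C^{-1}\partial_uC)+\partial_u(C^{-1}\partial_{\bar u}C)=0.
\end{equation}

Being real analytic, $C$ extends near the diagonal to a function $C(z,\bar w)$ which is holomorphic in $z$ and antiholomorphic in $w$. The same holds for $\theta$. Define
\[
M_x(z):=C(x)^{-1}C(z,\bar x)\in\GL(H).
\]
This map is holomorphic in $z$ near $x$, and
\begin{equation}\label{eq:M}
M_x(x)=1,\qquad M_x^{-1}dM_x=-2\,\theta(z,\bar x).
\end{equation}
Here $\theta(z,\bar x)$ is the purely holomorphic part of the Taylor series of $\theta$ at $x$. In particular, $M_x$ is an embedding near $x$ if the period map is immersive at $x$.

\subsection{A plurisubharmonic function on jets}

For $j\in J_k$ with origin $x$, write
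\[
M_x(j(t))=1+\sum_{1\le|I|\le k}g_I(j)\,t^I \pmod{(t)^{k+1}},\qquad \Phi(j):=\sum_I|g_I(j)|^2,
\]
the norms being taken at $x$. The function $\Phi$ is real analytic on $J_k$ and does not depend on the flat trivialization. We have $g_I(\lambda j)=\lambda^{|I|}g_I(j)$.

\begin{prop}\label{prop:psh}
There is $\eps>0$ such that $\Phi$ is plurisubharmonic on $\{\Phi<2\eps\}$. Moreover, let $s\mapsto j(s)$ be a holomorphic disc in this set, with origins $y(s)$, on which $\Phi$ is harmonic. Then each $g_I(j(s))$ is constant in a flat trivialization, and commutes with $\theta_s:=\theta(y'(s))$ and with $\theta_s^*$.
\end{prop}

\begin{proof}
Represent an arbitrary holomorphic disc of jets locally by a holomorphic map $\gamma(s,t)$, and put $y(s):=\gamma(s,0)$. Write $\partial,\bar\partial,\nabla,\bar\nabla$ for the derivatives in $s$ and $\bar s$ on $\End(y^*\V)$. Put $\Theta:=[\theta_s,\cdot]$, whose adjoint is $\Theta^*=[\theta_s^*,\cdot]$. Then $\partial=\nabla+\Theta$ and $\bar\partial=\bar\nabla+\Theta^*$. Define $\delta:=\nabla-\Theta$ and $\bar\delta:=\bar\nabla-\Theta^*$. Since $[\bar\nabla,\Theta]=[\nabla,\Theta^*]=0$, we have
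\[
\mathcal L:=\bar\partial\delta+\partial\bar\delta=\bar\nabla\nabla+\nabla\bar\nabla-\Theta^*\Theta-\Theta\Theta^*.
\]
Hence every smooth endomorphism $f$ satisfies
\begin{equation}\label{eq:bochner}
\partial\bar\partial|f|^2=N(f)+\operatorname{Re}\langle\mathcal Lf,f\rangle,
\end{equation}
where $N(f):=|\nabla f|^2+|\bar\nabla f|^2+|\Theta f|^2+|\Theta^*f|^2$.

Consider equation \eqref{eq:harm} in the variable $s$ for the function $C(\gamma(s,t),\overline{\gamma(s,\tau)})$. It holds when $\tau=t$. Its left side is holomorphic in $t$ and antiholomorphic in $\tau$, so it also holds when $\tau=0$. It thus holds for $\tilde C:=C(y(s))\,g(s,t)$, where $g(s,t):=M_{y(s)}(\gamma(s,t))$. Now
\[
\tilde C^{-1}\partial\tilde C=-2\theta_s+g^{-1}\delta g,\qquad \tilde C^{-1}\bar\partial\tilde C=-2\theta_s^*+g^{-1}\bar\delta g .
\]
Subtracting the equation at $t=0$, we get $\bar\partial(g^{-1}\delta g)+\partial(g^{-1}\bar\delta g)=0$, that is,
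\begin{equation}\label{eq:quad}
\mathcal Lg=(\bar\partial g)\,g^{-1}(\delta g)+(\partial g)\,g^{-1}(\bar\delta g).
\end{equation}
Put $\mathcal N:=\sum_{1\le|I|\le k}N(g_I)$. The four operators $\partial,\bar\partial,\delta,\bar\delta$ kill the constant term of $g$. Where $\Phi\le1$, the coefficients of $g^{-1}$ of degree at most $k$ have operator norm bounded in terms of $k$ and $p$. Taking the coefficient of $t^I$ in \eqref{eq:quad} therefore gives $|\mathcal Lg_I|\le c\,\mathcal N$. Summing \eqref{eq:bochner} over $I$, we obtain
\[
\partial\bar\partial\Phi\ge(1-c'\sqrt\Phi)\,\mathcal N,
\]
with $c'$ depending only on $k$ and $p$. For small $\eps$, we get $\partial\bar\partial\Phi\ge\mathcal N/2$ on $\{\Phi<2\eps\}$. Both statements follow.
\end{proof}

\begin{lem}\label{lem:bound}
For every compact subset $K\subset\bar J_k$, the function $\Phi$ is bounded on $K\cap J_k$.
\end{lem}

\begin{proof}
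In a chart, a jet in $K\cap J_k$ is represented by $z_i(t)=z_i(0)(1+q_i(t))$ for $i\le r$ and $z_i(t)=z_i(0)+q_i(t)$ for $i>r$. The $q_i$ are polynomials with bounded coefficients and no constant term. So the jet extends to a map to $V$ from a polydisc whose radius depends only on $K$.

Compose this map with the period map, and translate by the unitary group of $Q$ so that the origin goes to a fixed point of the period domain. Horizontal maps satisfy a Schwarz lemma, because the horizontal holomorphic sectional curvatures are bounded above by a negative constant \cite[Theorem 9.1]{GS}. Thus a smaller polydisc of uniform radius is sent into a fixed coordinate ball. By the Cauchy inequalities, the $k$-jet of the composite stays in a compact set. Finally, $\Phi$ is a continuous function of this jet.
\end{proof}

\begin{prop}\label{prop:null}
Every $j\in B_k$ with $\Phi(j)<\eps$ is a limit of centres of non-constant holomorphic discs in $\{\Phi<\eps\}$ on which $\Phi$ is harmonic.
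\end{prop}

\begin{proof}
We first modify $\Phi$ to get a global plurisubharmonic function of logarithmic growth. Put $\mu(j):=\inf\{r>0:\Phi(r^{-1}j)<\eps\}$. This function is continuous, and $\mu(\lambda j)=|\lambda|\mu(j)$. Over a Stein open subset of $J_k$, the Hartogs domain $\{(j,\lambda):|\lambda|\mu(j)<1\}$ is pseudoconvex, since $-\log(\eps-\Phi(\lambda j))$ is plurisubharmonic on it and tends to infinity at its relative boundary. Hence $\log\mu$ is plurisubharmonic or identically $-\infty$.

Put $\rho:=\mu^{2k}$, and define
\[
\Psi:=\frac{\Phi}{4k\eps}\ \text{ on }\{\rho\le1\},\qquad \Psi:=\frac{1+2\log\rho}{4k}=\frac1{4k}+\log\mu\ \text{ on }\{\rho\ge1\}.
\]
We have $\Phi/\eps\ge\rho\ge1+2\log\rho$ when $\rho\le1$, and $\Phi/\eps\le\rho\le1+2\log\rho$ when $1\le\rho\le2$. So on $\{\rho<2\}$, the function $\Psi$ is the maximum of the two expressions, which are both plurisubharmonic there. Thus $\Psi$ is plurisubharmonic on $J_k$. By Lemma~\ref{lem:bound} and the homogeneity of $\mu$, locally over $\bar V$,
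\begin{equation}\label{eq:growth}
\Psi\le\log\max_\xi\bigl(1,|\xi|^{1/w(\xi)}\bigr)+O(1),
\end{equation}
where $\xi$ runs over the fibre coordinates of $\bar J_k$ and $w(\xi)\le k$ is the weight of $\xi$.

Compactify $\bar J_k$ as the relative Proj of $(\bigoplus_mE_{k,m})[\xi_0]$, with $\xi_0$ of weight one. Let $W$ be a resolution which is an isomorphism over $\bar J_k$, let $\pi:W\to\bar V$ be the projection, and let $L$ be the pull-back of the line bundle $\mathcal O(k!)$. Locally over $\bar V$, it is generated by $\xi_0^{k!}$ and the $\xi^{k!/w(\xi)}$. Define a metric on $L|_{J_k}$ by $|\xi_0^{k!}|=e^{-k!\Psi}$. By \eqref{eq:growth}, its plurisubharmonic weights are locally bounded above on $W$. So it extends to a singular metric of semipositive curvature on $L$.

If $j\in J_k\setminus\Bp(L)$, then some section of $L^m\otimes\pi^*A^{-1}$ with $A$ ample does not vanish at $j$. Its restriction to $\bar J_k$ is a sum of sections of the bundles $E_{k,m'}\otimes A^{-1}$, so $j\notin B_k$. Thus $B_k\subset\Bp(L)$, and we apply Lemma~\ref{lem:discs} with $O=\{\Phi<\eps\}$.
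\end{proof}

\subsection{Split germs}

We use coordinates $(s,t)$ on $\C\times\C^p$, and write $\theta_t$ for any of $\theta_{t_1},\dots,\theta_{t_p}$.

\begin{lem}\label{lem:orth}
Let $\psi:(\C\times\C^p,0)\to V$ be a holomorphic germ along which $\langle\theta_s,\theta_t\rangle=0$. In a flat trivialization, $\theta_s$ is independent of $t$, each $\theta_t$ is independent of $s$, and $\theta_s,\theta_s^*$ commute with $\theta_t,\theta_t^*$. The pull-back of the Hodge metric is a product.
\end{lem}

\begin{proof}
Let $u,v$ be $s$ and one of the $t_i$, in either order. By \eqref{eq:flat},
\[
\partial_u|\theta_v|^2=\langle\nabla_v\theta_u,\theta_v\rangle=\partial_v\langle\theta_u,\theta_v\rangle=0,
\]
and then
\[
0=\partial_{\bar u}\partial_u|\theta_v|^2=|\nabla_u\theta_v|^2+|[\theta_u^*,\theta_v]|^2.
\]
We conclude by \eqref{eq:deriv} and the relation $\theta_u^*=-\theta_u^\dagger$.
\end{proof}

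Fix a point $x_0$ at which the period map is immersive. Choose a linear map $\ell:\End(H)\to\C^{\dim V}$ such that $\ell\circ M_{x_0}$ is a local biholomorphism at $x_0$. By the implicit function theorem, there is a small coordinate ball $U\ni x_0$ with the following property. For $x,y,z\in U$, there is a unique point $y\cdot_xz$ near $x_0$ such that $\ell(M_x(y\cdot_xz))=\ell(M_x(y)M_x(z))$. This point depends real analytically on $(x,y,z)$ and holomorphically on $(y,z)$. We write $y\perp_xz$ if
\begin{equation}\label{eq:perp}
M_x(y\cdot_xz)=M_x(y)M_x(z)=M_x(z)M_x(y),\qquad [M_x(y),M_x(z)^\dagger]=0 .
\end{equation}
This relation is symmetric in $y,z$ and closed in $(x,y,z)$. For fixed $x$ and $z$, it is given by holomorphic equations in $y$. So for any subset $S\subset U$, the set
\[
S^{\perp_x}:=\{y\in U: y\perp_xz\text{ for all }z\in S\}
\]
is a closed analytic subset of $U$ containing $x$.

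\begin{lem}\label{lem:glue}
Let $x\in U$. Let $\alpha:(\C,0)\to(V,x)$ and $\beta:(\C^p,0)\to(V,x)$ be holomorphic germs of generic ranks $1$ and $p$. They are the restrictions of a split $p$-germ to its two axes if and only if $\alpha(s)\perp_x\beta(t)$ for all small $s,t$.
\end{lem}

\begin{proof}
Let $\psi$ be split with axes $\alpha,\beta$. Let $\mathcal A\subset\End(H)$ be the unital algebra generated by the values of $\theta_s$ and $\theta_s^\dagger$, and define $\mathcal B$ in the same way from the $\theta_t$. These algebras commute by Lemma~\ref{lem:orth}. The same lemma and \eqref{eq:M} show that $\psi^*(M_x^{-1}dM_x)$ is the sum of an $\mathcal A$-valued form in $s$ and a $\mathcal B$-valued form in $t$. By integration, $M_x\circ\alpha$ takes values in $\mathcal A$, $M_x\circ\beta$ takes values in $\mathcal B$, and $M_x\circ\psi$ is their product. This gives \eqref{eq:perp}.

Conversely, put $\psi(s,t):=\alpha(s)\cdot_x\beta(t)$. Now let $\mathcal A$ and $\mathcal B$ be the $\dagger$-stable algebras generated by the values of $M_x\circ\alpha$ and of $M_x\circ\beta$. They commute. By \eqref{eq:M}, the purely holomorphic Taylor coefficients of $\theta_s$ lie in $\mathcal A$, and those of $\theta_t$ lie in $\mathcal B$. By \eqref{eq:deriv}, we have $\partial_{\bar u}\theta_v=-[\theta_u^\dagger,\theta_v]$ for all coordinates $u,v$. An induction on the total order shows that all the Taylor coefficients of $\theta_s$ lie in $\mathcal A$, and all those of $\theta_t$ lie in $\mathcal B$. So $\theta_t$ and $\theta_s^*$ are commuting nilpotent endomorphisms, and $\tr(\theta_t\theta_s^*)=0$. The pull-back of the Hodge metric is a product by Lemma~\ref{lem:orth}, so $\psi$ has generic rank $p+1$.
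\end{proof}

By resolution of singularities, an analytic germ of dimension at least $q$ receives a holomorphic germ from $(\C^q,0)$ of generic rank $q$. Hence there is a split $p$-germ at $x$ as soon as there are analytic sets $S$ and $T$ with
\begin{equation}\label{eq:crit}
\dim_xS\ge1,\qquad\dim_xT\ge p,\qquad S\subset T^{\perp_x}.
\end{equation}

\begin{lem}\label{lem:closed}
The set of origins of split $p$-germs is Euclidean closed in the open set where the period map is immersive.
\end{lem}

\begin{proof}
Let $x_\nu\to x_0$ be origins of split $p$-germs with axes $\alpha_\nu,\beta_\nu$. Put $T_\nu:=(\im\alpha_\nu)^{\perp_{x_\nu}}$ and $S_\nu:=T_\nu^{\perp_{x_\nu}}$. These are closed analytic subsets of the fixed ball $U$. By Lemma~\ref{lem:glue}, their dimensions at $x_\nu$ are at least $p$ and $1$ respectively. Along a subsequence, they converge in the sense of Kuratowski to closed subsets $T_\infty$ and $S_\infty$ of $U$, and $T_\infty\subset S_\infty^{\perp_{x_0}}$. Put $T:=S_\infty^{\perp_{x_0}}$ and $S:=T^{\perp_{x_0}}$. These analytic sets contain $T_\infty$ and $S_\infty$. By Lemma~\ref{lem:semicont}, they satisfy \eqref{eq:crit} at $x_0$.
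\end{proof}

\subsection{Base locus and split germs}

For a $k$-jet $j$ with origin $x\in U$, let $S(j)$ be the set of $y\in U$ such that \eqref{eq:perp} holds to order $k$ after substituting $z=j(t)$. It is defined by holomorphic equations in $y$ which depend continuously on $j$. Moreover, $S(\lambda j)=S(j)$ for $\lambda\in\C^*$.

\begin{prop}\label{prop:move}
If $j\in B_k$ has origin $x_0$, then $\dim_{x_0}S(j)\ge1$.
\end{prop}

\begin{proof}
After rescaling, $\Phi(j)<\eps$. Consider a non-constant disc $j(s)$ near $j$ on which $\Phi$ is harmonic. Let $y(s)$ be its origins and put $x:=y(0)$. By Proposition~\ref{prop:null} and Lemma~\ref{lem:semicont}, it is enough to prove that $\dim_xS(j(0))\ge1$.

By Proposition~\ref{prop:psh}, we have, to order $k$ in $t$,
\[
C(y(s),\overline{y(s)})^{-1}\,C(j(s)(t),\overline{y(s)})=M_x(j(0)(t)).
\]
The curve $y$ is not constant, since otherwise $j(s)$ would be constant, $M_x$ being an embedding. The left side is a power series in $s$ and $\bar s$. Setting $\bar s=0$ gives
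\[
M_x(j(s)(t))=M_x(y(s))\,M_x(j(0)(t)).
\]
By \eqref{eq:M}, the endomorphism $M_x(y(s))$ lies in the unital algebra generated by the values of $\theta_s$. By Proposition~\ref{prop:psh}, this algebra commutes with every $g_I(j(0))$ and every $g_I(j(0))^\dagger$. Thus $y(s)\in S(j(0))$ for small $s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
By Lemmas~\ref{lem:formal} and~\ref{lem:closed}, we can suppose that $x=x_0$ is the origin of an immersive formal germ $\gamma$ with $j_k\gamma\in B_k$ for all $k$. The germs at $x$ of the sets $S(j_k\gamma)$ decrease with $k$, so they are eventually constant. They have positive dimension by Proposition~\ref{prop:move}. Choose a non-constant disc $\alpha$ in $U$, centred at $x$, whose germ lies in all of them. By analytic continuation, $\im\alpha\subset S(j_k\gamma)$ for every $k$.

So $\gamma$ formally satisfies the equations of $T:=(\im\alpha)^{\perp_x}$. As $\gamma$ is immersive, it gives a surjection $\widehat{\mathcal O}_{T,x}\to\C[[t_1,\dots,t_p]]$. Hence $\dim_xT\ge p$, and \eqref{eq:crit} holds with $S:=T^{\perp_x}\supset\im\alpha$.
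\end{proof}

\section{Varieties supporting an integral PVHS}\label{sec:integral}

Here we show that (b) implies (c) in Theorem~\ref{thm:main}, and we prove Theorem~\ref{thm:simple} and Corollary~\ref{cor:charp}.

\subsection{Monodromy and transcendence}\label{sec:tools}

Consider a $\Z$-PVHS on a smooth connected quasiprojective variety $W$. Let $\mathbf H$ be its algebraic monodromy group, that is, the identity component of the $\Q$-Zariski closure of the monodromy. We use three known results.

\medskip\noindent\emph{Structure} (\cite{And}, \cite[III.A]{GGK}). The group $\mathbf H$ is semisimple, and normal in the generic Mumford--Tate group. The lifted period map takes values in one orbit $\Dom_W$ of $\mathbf H(\R)^+$, the \emph{monodromy domain}. It is open in a projective orbit $\check\Dom_W$ of $\mathbf H(\C)$. The almost $\Q$-simple factors $\mathbf H_\alpha$ give decompositions $\h=\bigoplus\h_\alpha$ and $\Dom_W=\prod\Dom_\alpha$. On a finite \'etale cover, $\h_\alpha$ underlies a $\Z$-PVHS with Mumford--Tate domain $\Dom_\alpha$. The Higgs field takes values in $\h_\C$, and its component in $\h_{\alpha,\C}$ is the differential of the map to $\Dom_\alpha$.

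\medskip\noindent\emph{Algebraicity} \cite{BBT}. A period map to an arithmetic quotient is the composite of a dominant morphism to a quasiprojective variety, the \emph{period image}, and of a closed analytic embedding.

\medskip\noindent\emph{Ax--Schanuel} \cite[Theorem 1.1]{BT}. Let $\mathcal W\subset W\times\check\Dom_W$ be the graph of the multivalued period map, and let $Z\subset W\times\check\Dom_W$ be an algebraic subvariety. A component of $Z\cap\mathcal W$ of codimension less than $\operatorname{codim}Z+\operatorname{codim}\mathcal W$ has a projection which is not Zariski dense in $W$.

\medskip
We only need the case $Z=W\times R$. Suppose that a holomorphic map from a polydisc has Zariski dense image in $W$, and that its lifted periods lie in an algebraic subset $R\subset\check\Dom_W$. Then
\begin{equation}\label{eq:AS}
\dim\Dom_W\le\dim W+\dim R.
\end{equation}

\subsection{The Zariski closure of a split germ}

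Let $\V$ be a $\Z$-PVHS on $V$. Split germs lift to finite \'etale covers, and condition (c) descends from them. So we can suppose that the period map is $\phi:V\to\Gamma\backslash\Dom$, with $\Dom$ the full period domain and $\Gamma$ a neat arithmetic group.

Let $\psi$ be a split $p$-germ at a point $x$ where $\phi$ is immersive. The Zariski closure $Y\subset V$ of its image is irreducible and contains $x$. Let $\mathbf H_\alpha$ and $\Dom_\alpha$ be the factors attached to a resolution of $Y$, and put $\Gamma_\alpha:=\Gamma\cap\mathbf H_\alpha(\R)^+$. Choose a connected finite \'etale cover $Y'$ of this resolution whose monodromy lies in $\prod\Gamma_\alpha$. We get period maps
\[
\phi_\alpha:Y'\to X_\alpha:=\Gamma_\alpha\backslash\Dom_\alpha,
\]
whose product is generically immersive. Restrict $\psi$ to a small polydisc centred at a general point of its source, and lift it to $Y'$. Its image is still Zariski dense.

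Let $I_1$ be the set of $\alpha$ such that $\phi_\alpha\circ\psi$ depends only on $s$. Let $I_2$ be the set of the other $\alpha$ such that it depends only on $t$, and let $I_0$ be the set of the remaining indices. For $i=1,2$, let $Y_i$ be the normalization of the period image of $(\phi_\alpha)_{\alpha\in I_i}$. It is a point if $I_i$ is empty. Put
\[
\Pi:=Y_1\times Y_2\times\prod_{\alpha\in I_0}X_\alpha .
\]

\begin{prop}\label{prop:grid}
The map $Y'\to\Pi$ is generically a local biholomorphism.
\end{prop}

\begin{proof}
The map is generically immersive, so we have to prove that $\dim\Pi\le\dim Y'$. The image of $\psi$ in $Y_1\times Y_2$ is a product of two Zariski dense subsets. So $Y'\to Y_1\times Y_2$ is dominant. Let $Y^\circ\subset Y'$ be a dense open subset on which its fibres have dimension $c:=\dim Y'-\dim Y_1-\dim Y_2$. We can suppose that $\psi$ takes values in $Y^\circ$. With $\Dom_0:=\prod_{\alpha\in I_0}\Dom_\alpha$, we have to prove that $\dim\Dom_0\le c$.

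For $a\ge1$, consider the map
\[
\chi:(s_1,\dots,s_a,t_1,\dots,t_a)\longmapsto\bigl(\psi(s_i,t_j)\bigr)_{i,j}\in(Y^\circ)^{a^2},
\]
where now each $t_j$ is a point of $\C^p$. Let $W$ be the smooth locus of the Zariski closure of its image. We restrict $\chi$ to a polydisc on which it takes values in $W$. The image of $W$ in $(Y_1\times Y_2)^{a^2}$ lies in a copy of $Y_1^a\times Y_2^a$. Hence
\begin{equation}\label{eq:W}
\dim W\le a^2c+a(\dim Y_1+\dim Y_2).
\end{equation}

Equip $W$ with the $\Z$-PVHS $\bigoplus\mathrm{pr}_{ij}^*\h_\alpha$, the sum being over the triples $(\alpha,i,j)$ with $\alpha\in I_0$. We claim that its monodromy Lie algebra $\mathfrak m$ is the whole of $\bigoplus_{(\alpha,i,j)}\h_\alpha$. Each $\mathrm{pr}_{ij}:W\to Y'$ is dominant, so for fixed $(i,j)$ the algebra $\mathfrak m$ surjects onto $\bigoplus_{\alpha\in I_0}\h_\alpha$. As $\mathfrak m$ is semisimple and the $\h_\alpha$ are simple, it is enough to show that the projections of indices $(\alpha,i,j)$ and $(\alpha',i',j')$ have different kernels when $(i,j)\ne(i',j')$.

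If $i\ne i'$, evaluate the Higgs field on $\partial\chi/\partial s_i$ at a general point. We obtain an element of $\mathfrak m_\C$ whose $(\alpha',i',j')$-component is zero. Its $(\alpha,i,j)$-component is not zero, because $\alpha\in I_0$. If $j\ne j'$, differentiate in a suitable coordinate of $t_j$ instead. This proves the claim, and so $\Dom_W=\Dom_0^{a^2}$.

Next we bound the periods of $\chi$. The Hodge filtration $F$ of $\psi^*\V$ is parallel for $\nabla=d-\theta-\theta^*$. By Lemma~\ref{lem:orth}, the restriction of this connection to a slice $\{s\}\times\C^p$ does not depend on $s$. Parallel transport along the segment from $0$ to $t$ therefore gives $u(t)\in\GL(H)$ such that
\[
F(s,t)=u(t)\,F(s,0)\quad\text{for all }s .
\]
Let $\mathrm{Fl}$ be the variety of flags of the type of $F$. The array $(F(s_i,t_j))_{i,j}$ lies in the image of the morphism
\[
\mathrm{Fl}^a\times\GL(H)^a\to\mathrm{Fl}^{a^2},\qquad \bigl((F_i),(u_j)\bigr)\mapsto(u_jF_i)_{i,j},
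\]
which has dimension $O(a)$. Intersect this image with $\check\Dom_{Y'}^{a^2}$ and project to $\check\Dom_0^{a^2}$. We find that the lifted periods of $\chi$ lie in an algebraic set $R$ of dimension $O(a)$.

Now \eqref{eq:AS} and \eqref{eq:W} give $a^2\dim\Dom_0\le a^2c+O(a)$. We conclude by letting $a$ tend to infinity.
\end{proof}

\begin{lem}\label{lem:rank}
For $\alpha\in I_0$, the manifold $X_\alpha$ is an irreducible locally symmetric variety of rank at least two, and $l(X_\alpha)+\dim\Pi-\dim X_\alpha\ge p$. If $I_0$ is empty, then $\dim Y_1\ge1$ and $\dim Y_2\ge p$.
\end{lem}

\begin{proof}
Let $\alpha\in I_0$. By Proposition~\ref{prop:grid}, the horizontal map $\phi_\alpha$ is generically submersive. So $\h_\alpha$ has only the Hodge types $(-1,1)$, $(0,0)$ and $(1,-1)$, and $\Dom_\alpha$ is a bounded symmetric domain. The lattice is irreducible because $\h_\alpha$ is $\Q$-simple.

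At a general point, let $v\ne0$ be the derivative of $\phi_\alpha\circ\psi$ in $s$, and let $w$ be any derivative in $t$, both seen in $\h_\alpha^{-1,1}$. As $\V$ is real, $\theta^*$ is the complex conjugate of $\theta$. So Lemma~\ref{lem:orth} gives $[v,w]=[\bar v,w]=0$, and $R(v,\bar v)w=-[[v,\bar v],w]=0$. Hence the generic rank of $\phi_\alpha\circ\psi$ in $t$ is at most $l(X_\alpha)$. It is positive since $\alpha\in I_0$, so $X_\alpha$ has rank at least two. All the inequalities now follow, because the map induced by $\psi$ to $\Pi$ has generic rank $1$ in $s$ and $p$ in $t$.
\end{proof}

\subsection{Products and subvarieties of higher rank}

\begin{proof}[Proof of (b)$\Rightarrow$(c) in Theorem~\ref{thm:main}]
We keep the notation above. The variety $\Pi$ is normal and quasiprojective, and $Y'\to\Pi$ is a dominant morphism. The natural holomorphic map $\Pi\to\Gamma\backslash\Dom$ has discrete fibres. Since $\phi$ is a proper immersion, the projection from the analytic fibre product
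\[
V\times_{\Gamma\backslash\Dom}\Pi\longrightarrow\Pi
\]
is proper, and is a closed embedding locally on the source. By Proposition~\ref{prop:grid}, the image of $Y'$ lies in a component of dimension $\dim\Pi$. Let $\Pi'$ be the normalization of this component. As $\Pi$ is normal, each local branch of the component maps isomorphically onto a germ of $\Pi$. So $\Pi'\to\Pi$ is a finite unramified covering. By the Riemann existence theorem it is algebraic, and so is the lift $Y'\to\Pi'$.

The morphism $Y'\to V$ is proper, so $Y'\to\Pi'$ is proper, hence surjective. The graph of $\Pi'\to V$ is then the image of $Y'$ in $\Pi'\times V$. It follows that $\Pi'\to V$ is algebraic and proper, with image $Y$. Its fibres are discrete, so it is finite.

A subgroup of finite index in a product of groups contains a product of subgroups of finite index. Passing to a further cover, we get a finite surjection
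\[
Y_1'\times Y_2'\times\prod_{\alpha\in I_0}X'_\alpha\longrightarrow Y,
\]
where each factor is a finite \'etale cover of the corresponding factor of $\Pi$. Choose a point above $x$. If there is some $\alpha\in I_0$, let $X:=X'_\alpha$ and let $B$ be the product of the other factors. Otherwise, let $B:=Y_2'$ and let $X$ be the normalization of a closed curve in $Y_1'$ through the projection of the chosen point. Lemma~\ref{lem:rank} gives (c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
Choose a Hodge generic point $x$ at which the period map is immersive. Theorem~\ref{thm:local} gives a split $1$-germ at $x$. Its Zariski closure $Y$ contains $x$, so $Y'$ and $V$ have the same generic Mumford--Tate group. The algebraic monodromy group of $Y'$ is thus a normal subgroup of that of $V$. It is not trivial, since the period map of $Y'$ is not constant. Hence the two groups are equal, and there is a single index $\alpha$. By Lemma~\ref{lem:rank}, it belongs to $I_0$, and $\Dom_V=\Dom_\alpha$ is a bounded symmetric domain of rank at least two. Finally, $\dim\Dom_V=\dim Y\le\dim V\le\dim\Dom_V$.
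\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:charp}]
By Theorem~\ref{thm:simple}, $U:=V\setminus\GG(V)$ is dense. For some $k$, finitely many sections $P_i$ of $E_{k,m_i}\otimes A_i^{-1}$, with $A_i$ ample, have no common zero among the immersive jets over $U$. Choose $r$ such that every $A_i^r\otimes A^{-1}$ is ample. The description of $\bar J_k$ by Taylor coefficients makes sense over any ring, so all of this spreads out over some $R$.

The map $f$ is generically immersive, so some $f^*P_i$ is not zero. Let $\omega$ be the logarithmic canonical bundle of $(C,f^{-1}(D)_{\rm red})$. On this pair, $E_{k,m_i}$ has a filtration whose graded pieces are of the form $\omega^e$ with $0\le e\le m_i$. Hence some $\omega^e\otimes f^*A_i^{-1}$ has a non-zero section. It follows that $\deg\omega>0$ and $\deg f^*A\le r\,m_i\deg\omega$.
\end{proof}

\section{The case of products and locally symmetric varieties}\label{sec:ls}

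It remains to show that (c) implies (a) in Theorem~\ref{thm:main}, and to prove Proposition~\ref{prop:order}.

\subsection{A vanishing lemma}

Let $X=\Lambda\backslash\Sigma$ be an irreducible locally symmetric variety of rank at least two, and let $G$ be the identity component of the automorphism group of $\Sigma$. The lattice is arithmetic by Margulis's theorem. Passing to a finite cover, we suppose that it is neat and contained in $G$.

By the polydisc theorem, the maximum defining $l(X)$ is reached at a root vector. This vector generates a subgroup $G_1\subset G$ locally isomorphic to $\mathrm{SU}(1,1)$. The orbit of $G_1$ and of its centralizer gives a holomorphic embedding
\[
e:\Delta\times\Sigma'\to\Sigma,\qquad \dim\Sigma'=l(X),
\]
where $G_1$ acts transitively on the disc $\Delta$ and trivially on $\Sigma'$ (see \cite{Wolf}). Fix a germ $\beta':(\C^p,0)\to\Sigma'$. For $g\in G$, let $\tau_g$ be the $k$-jet in $X$ of $t\mapsto g\,e(0,\beta'(t))$.

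\begin{lem}\label{lem:vanish}
Let $f:X\to\bar V$ be a morphism with finite fibres, and let $A$ be ample on $\bar V$. Let $\mathcal E$ be the bundle on $X$ of polynomials of weight at most $m$ on $k$-jets. Then every holomorphic section $P$ of $\mathcal E\otimes f^*A^{-1}$ vanishes on all the $\tau_g$.
\end{lem}

\begin{proof}
We first bound $P$ at infinity. The bundle $\mathcal E$ comes from a homogeneous bundle on $\Sigma$. Give it an invariant metric, and give $A$ a smooth metric of positive curvature. By homogeneity, $dd^c\log\|P\|\ge-c\,\omega$, where $\omega$ is the Bergman form.

The Baily--Borel compactification $X^*$ is normal, and a power of $K_X$ extends to a very ample line bundle on it. Its boundary has codimension at least two, because $X$ is irreducible of dimension at least two \cite{BB}. Let $(F_i)$ be a basis of sections of this very ample bundle. The invariant metric on $K_X$ has curvature a positive multiple of $\omega$. So for large $N$, the function $\log\|P\|-N\log\|F_i\|$ is plurisubharmonic on $X\cap\{F_i\ne0\}$. On a normal space, such a function is locally bounded above near an analytic subset of codimension at least two \cite{GR}. Hence $\|P\|\le c\max_i\|F_i\|^N$.

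By \cite[Theorem 3.1 and Proposition 3.4]{Mum}, the norms $\|F_i\|$ grow at most like a power of the logarithm of an equation of the boundary, on a smooth toroidal compactification. So the same holds for $\|P\|$, on any smooth projective compactification $\bar X$ which dominates a toroidal one. Choose $\bar X$ such that $f$ extends to it. As $f^*A$ is big, there are $r\ge1$, an ample bundle $A'$ on $\bar X$, and a non-zero section $\eta$ of $f^*A^r\otimes A'^{-1}$ which vanishes on the boundary.

Put $P':=\eta P^r$, and give $A'$ a smooth metric of positive curvature. By invariance, $|P(\tau_g)|\le c\|P\|$. So the continuous function $g\mapsto|P'(\tau_g)|$ on $\Lambda\backslash G$ tends to zero at infinity. Suppose it is not identically zero. Then it has a positive maximum at some $g_0$.

The jets of the maps $t\mapsto g_0\,e(s,\beta'(t))$ depend holomorphically on $s\in\Delta$, and they have the form $\tau_{g_0g_1}$ with $g_1\in G_1$. Evaluating $P'$ on them gives a holomorphic section of $A'^{-1}$ along an immersed disc. The logarithm of its norm is strictly subharmonic near $s=0$ and has a maximum there, which is impossible. So $P(\tau_g)=0$ wherever $\eta\ne0$, hence for all $g$.
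\end{proof}

\begin{proof}[Proof of (c)$\Rightarrow$(a) in Theorem~\ref{thm:main}]
Let $f:X\times B\to V$ be as in (c). It is generically an immersion. Since $\GG^p_k(V)$ is closed, it is enough to find, at a general point $(y,b)$, an immersive $k$-jet of $X\times B$ which $f$ sends into $B_k$. Let $P$ be any section of $E_{k,m}\otimes A^{-1}$ with $A$ ample.

Suppose $X$ is a curve, with smooth compactification $\bar X$. For a smooth dense open subset $B^\circ\subset B$, the map $f$ extends to $\bar X\times B^\circ\to\bar V$, and the preimage of $D$ lies in $(\bar X\setminus X)\times B^\circ$. Choose an immersive germ $\beta:(\C^p,0)\to(B^\circ,b)$. The jets of $t\mapsto(y,\beta(t))$ extend to logarithmic jets for all $y\in\bar X$. Evaluating $f^*P$ on them gives a section of $f^*A^{-1}$ on $\bar X\times\{b\}$. This bundle has negative degree, so the section is zero.

Suppose $X$ has rank at least two. As $l(X)+\dim B\ge p$, there is an immersive germ $(\beta',\beta):(\C^p,0)\to\Sigma'\times B$ with $\beta(0)=b$. Apply Lemma~\ref{lem:vanish} to the morphism $f(\cdot,b)$ and to the polynomial $j\mapsto P(f(j,\beta))$. It shows that $P$ vanishes on the jets $f(\tau_g,\beta)$. The jets $(\tau_g,\beta)$ are immersive, and their origins cover $X\times\{b\}$.
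\end{proof}

Together with Theorem~\ref{thm:local} and Section~\ref{sec:integral}, this proves Theorem~\ref{thm:main}.

\subsection{Example: hypersurfaces in quotients of polydiscs}

\begin{proof}[Proof of Proposition~\ref{prop:order}]
Let $n\ge k+4$. Take a quaternion division algebra over a totally real field of degree $n$ which is split at all the real places. It gives a neat irreducible cocompact arithmetic lattice $\Lambda\subset\mathrm{PU}(1,1)^n$. Let $V$ be a smooth ample hypersurface of $\Lambda\backslash\Delta^n$, with the restriction of the adjoint $\Z$-PVHS. Its period map is immersive. By the Lefschetz theorem, $\pi_1(V)=\Lambda$, so the monodromy is almost $\Q$-simple with domain $\Delta^n$. As $\dim V<n$, Theorem~\ref{thm:simple} gives $\GG(V)\ne V$.

Write $\Delta^n=\Delta^{k+2}\times\Delta^q$, with $q\ge2$. Let $K$ be the set of $k$-jets of curves in $V$ whose lifts have the form $(z,j)$, where $z\in\Delta^{k+2}$ is constant and $j$ is a jet in $\Delta^q$. Near a general point of $V$, the projection to $\Delta^{k+2}$ has constant rank, and its fibres are smooth of dimension at least $q-1\ge1$. So $K$ contains an immersive jet at a general point. It remains to prove that $K\subset B_k$.

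Choose a continuous $\mathrm{PU}(1,1)^q$-invariant function $\nu\ge0$ on the $k$-jets of $\Delta^q$ which is proper on each fibre. The subsets $K_c:=\{\nu(j)\le c\}$ are compact and cover $K$. Suppose that a section $P$ of $E_{k,m}\otimes A^{-1}$, with $A$ ample, does not vanish on $K_c$. For a metric of positive curvature on $A$, the function $|P|$ has a positive maximum on $K_c$ at some jet $(z_0,j)$.

With $j$ fixed, the condition that $(z,j)$ be a jet of the hypersurface $V$ consists of $k+1$ holomorphic equations on $z\in\Delta^{k+2}$. So it holds on a curve through $z_0$, and the corresponding jets lie in $K_c$. On the normalization of this curve, $\log|P|$ is subharmonic and has a maximum, so it is locally constant. This contradicts the positivity of the curvature of $A$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{And} Y. Andr\'e, Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part, \emph{Compositio Math.} 82 (1992).
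\bibitem{BB} W. Baily, A. Borel, Compactification of arithmetic quotients of bounded symmetric domains, \emph{Ann. of Math.} 84 (1966).
\bibitem{BBT} B. Bakker, Y. Brunebarbe, J. Tsimerman, o-minimal GAGA and a conjecture of Griffiths, \emph{Invent. Math.} 232 (2023).
\bibitem{BT} B. Bakker, J. Tsimerman, The Ax--Schanuel conjecture for variations of Hodge structures, \emph{Invent. Math.} 217 (2019).
\bibitem{BC} Y. Brunebarbe, B. Cadorel, Hyperbolicity of varieties supporting a variation of Hodge structure, \emph{Int. Math. Res. Not.} (2020).
\bibitem{BKT} Y. Brunebarbe, B. Klingler, B. Totaro, Symmetric differentials and the fundamental group, \emph{Duke Math. J.} 162 (2013).
\bibitem{CHSZ} K. Chen, T. Hu, R. Sun, K. Zuo, On the distribution of non-rigid families in the moduli spaces, arXiv:2408.11604.
\bibitem{Dem97} J.-P. Demailly, Algebraic criteria for Kobayashi hyperbolic projective varieties and jet differentials, \emph{Proc. Sympos. Pure Math.} 62 (1997).
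\bibitem{Dem12} J.-P. Demailly, \emph{Analytic methods in algebraic geometry}, International Press, 2012.
\bibitem{DL} G. Dethloff, S. Lu, Logarithmic jet bundles and applications, \emph{Osaka J. Math.} 38 (2001).
\bibitem{DR} S. Diverio, E. Rousseau, The exceptional set and the Green--Griffiths locus do not always coincide, \emph{Enseign. Math.} 61 (2015).
\bibitem{ELMNP} L. Ein, R. Lazarsfeld, M. Musta\c t\u a, M. Nakamaye, M. Popa, Restricted volumes and base loci of linear series, \emph{Amer. J. Math.} 131 (2009).
\bibitem{Gao} Z. Gao, Generic rank of Betti map and unlikely intersections, \emph{Compositio Math.} 156 (2020).
\bibitem{GR} H. Grauert, R. Remmert, Plurisubharmonische Funktionen in komplexen R\"aumen, \emph{Math. Z.} 65 (1956).
\bibitem{GG} M. Green, P. Griffiths, Two applications of algebraic geometry to entire holomorphic mappings, \emph{The Chern Symposium 1979}, Springer, 1980.
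\bibitem{GGK} M. Green, P. Griffiths, M. Kerr, \emph{Mumford--Tate groups and domains}, Princeton University Press, 2012.
\bibitem{GS} P. Griffiths, W. Schmid, Locally homogeneous complex manifolds, \emph{Acta Math.} 123 (1969).
\bibitem{Lang} S. Lang, Hyperbolic and Diophantine analysis, \emph{Bull. Amer. Math. Soc.} 14 (1986).
\bibitem{Mok} N. Mok, \emph{Metric rigidity theorems on Hermitian locally symmetric manifolds}, World Scientific, 1989.
\bibitem{Mum} D. Mumford, Hirzebruch's proportionality theorem in the non-compact case, \emph{Invent. Math.} 42 (1977).
\bibitem{PR} G. Pacienza, E. Rousseau, Generalized Demailly--Semple jet bundles and holomorphic mappings into complex manifolds, \emph{J. Math. Pures Appl.} 96 (2011).
\bibitem{Rap} \'E. Rapion, Intermediate hyperbolicity of varieties supporting a variation of Hodge structure, arXiv:2608.22682.
\bibitem{Sim} C. Simpson, Constructing variations of Hodge structure using Yang--Mills theory and applications to uniformization, \emph{J. Amer. Math. Soc.} 1 (1988).
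\bibitem{Wolf} J. Wolf, Fine structure of Hermitian symmetric spaces, in \emph{Symmetric spaces}, Marcel Dekker, 1972.
\bibitem{Zuo} K. Zuo, On the negativity of kernels of Kodaira--Spencer maps on Hodge bundles and applications, \emph{Asian J. Math.} 4 (2000).
\end{thebibliography}

\end{document}
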